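\documentclass[a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,microtype,enumitem,amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\usepackage[colorlinks=true,citecolor=red,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\D}{\mathcal D}
\newcommand{\bigO}{\mathcal O}
\newcommand{\dn}{\partial_{\mathrm n}}
\newcommand{\detz}{\det\nolimits_\zeta}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\erfc}{erfc}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\allowdisplaybreaks
\numberwithin{equation}{section}

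\title{Asymptotics for partition functions of random normal matrix models\\ with hard walls of arbitrary shape}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider determinantal planar Coulomb gases with a general potential and a hard wall along the boundary of a smooth domain in the bulk. The domain may have any shape and any finite connectivity, and no symmetry is assumed. We expand the logarithm of the hole probability through the constant term, with explicit coefficients and the optimal remainder $\bigO(n^{-1/2})$. The coefficient of $\log n$ is one third of the Euler characteristic. The term of order one involves the determinant of the Dirichlet Laplacian, two Liouville actions and a Riemann theta function. We also treat gases confined to a union of Jordan domains, and non-radial linear statistics.
\end{abstract}

\section{Introduction and statement of results}

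The probability that a planar Coulomb gas leaves a region $U$ empty is the ratio of a partition function with a hard wall to the unconstrained one. In the determinantal case, its expansion through the constant term is known when both the potential and $U$ are rotation invariant. The partition function is then a product of one-dimensional integrals. The purpose of this paper is to remove both symmetry assumptions.

\subsection{Background and related work}

\paragraph{Hole probabilities.}
Forrester \cite{F} found the first terms for a disk in the Ginibre ensemble. Charlier \cite{C21} reached the constant term for centered annuli in Mittag--Leffler ensembles and discovered the oscillating theta term. General radial potentials were treated by Allard, Forrester, Lahiry and Shen \cite{AFLS} and by Noda \cite{N}. The latter work is our starting point. Its Theorems 1.2--1.4 concern a centered annulus, disk complement and disk, allow a radial perturbation and circular jumps, and have remainder $\bigO(n^{-1/12}(\log n)^3)$.

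Without rotation invariance, the term of order $n^2$ was determined by Adhikari and Reddy \cite{AR}, Adhikari \cite{A} and Charlier \cite{C23}, and for a half-plane by Byun \cite{B}. To our knowledge, the subsequent terms have not been determined for non-radial holes in the bulk.

\paragraph{Free energy without rotation invariance.}
Byun, Hedenmalm, Wennman and Yoo \cite{BHWY} recently obtained the full expansion of the unconstrained free energy for regular real-analytic potentials with a connected droplet. Hard walls are not covered there. Gases on a Jordan curve, and gases in a Jordan domain without a confining field, were studied in \cite{J,JW} and \cite{JV}. In these works the constant term contains a Fredholm determinant of Grunsky type. In \cite{JW} it also contains the Dirichlet energy of the logarithm of the equilibrium density. Both features reappear here.

\paragraph{Methods.}
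We write the hole probability as a quotient of two Gram determinants on the space of holomorphic functions in $U$. Several ingredients are borrowed. Localization by H\"ormander's estimate follows \cite{AHM}. The comparison of a Bergman determinant with a spectral determinant is a version, for domains with boundary, of the Quillen anomaly used for closed surfaces in \cite{KMMW}. The reduction of a Gram determinant to traces of random unitary matrices is in the spirit of \cite{J}. We also use the Kerzman--Stein identity \cite{KS} and the gluing formula of \cite{BFK}. Our argument shows that four numerical coefficients are absolute constants, and we read off their values from the radial disk case in \cite{N}.

\subsection{The model and the hard-wall regions}

Write $dA=dx\,dy/\pi$ and $\Delta=\partial\bar\partial$. For a weight $w\ge0$ and an open set $U$, put
\[
Z_{n,U}[w]:=\int_{(\C\setminus U)^n}\prod_{j<k}|z_j-z_k|^2\prod_{j=1}^nw(z_j)\,dA(z_j),
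\qquad
\mathcal P_n[w,U]:=\frac{Z_{n,U}[w]}{Z_{n,\emptyset}[w]}.
\]
Let $\mu$ be the equilibrium measure of a potential $Q$, and let $S$ be its support, the droplet.

\begin{assumption}\label{ass}
The potential, the region and the weight satisfy the following conditions.
\begin{enumerate}[label=\textup{(\arabic*)}]
\item $Q:\C\to\R$ is continuous and $\liminf_{z\to\infty}Q(z)/\log|z|^2>1$.
\item $U$ is a bounded domain whose boundary consists of disjoint $C^\infty$ Jordan curves $\Gamma_0,\dots,\Gamma_m$, with $\Gamma_0$ the outer one. Its closure lies in the interior of $S$. Near $\overline U$, the potential is $C^\infty$ and $\rho:=\Delta Q>0$.
\item $w_n=W_ne^{-nQ}$, where $0\le W_n\le C(1+|z|^{2\alpha})$ for some $\alpha>-1$. In a fixed neighborhood of $\overline U$ we have $W_n=e^\lambda$, with $\lambda$ real, smooth and independent of $n$.
\end{enumerate}
\end{assumption}

No condition is placed on the boundary or the topology of the droplet. Away from $\overline U$, the factor $W_n$ may contain a root singularity and arbitrary $n$-dependent jumps. We write $\chi:=1-m$ for the Euler characteristic of $U$.

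\subsection{Main results}

The coefficients are listed in Section~\ref{sec:coeff}.

\begin{theorem}[Bounded hard-wall region]\label{thm:main}
Under Assumption~\ref{ass}, as $n\to\infty$,
\[
\log\mathcal P_n[w_n,U]=C_1n^2+C_2\,n\log n+C_3\,n+C_4\sqrt n+C_5\log n+C_6+\log\Theta(x_n)+\bigO(n^{-1/2}),
\]
where $C_1,\dots,C_6$ are given by \eqref{C1}--\eqref{C6}, and the Riemann theta function $\Theta$ and its argument $x_n$ by \eqref{theta}. If $\lambda=0$, then $C_5=\chi/3$. If $U$ is simply connected, the theta term is absent.
\end{theorem}

Adding \cite[Theorem 1.1]{BHWY} gives the expansion of $\log Z_{n,U}[e^{-nQ}]$ itself for the potentials considered there.

\begin{remark}\label{rem:sharp}
The remainder cannot be replaced by $o(n^{-1/2})$. By Lemma~\ref{lem:loc} below, the hole probability for $(n,\lambda=-Q)$ equals that for $(n+1,\lambda=0)$ up to a factor $1+\bigO(n^{-\infty})$. The explicit parts of the two expansions differ by $C_4(\sqrt{n+1}-\sqrt n)+\bigO(1/n)$, and $C_4<0$.
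\end{remark}

The next result is the non-radial counterpart of the disk-complement case.

\begin{theorem}[Unbounded hard-wall region]\label{thm:ext}
Let $Q$ satisfy Assumption~\ref{ass}(1). Let $\Omega$ be a union of $p\ge1$ disjoint closed Jordan domains with $C^\infty$ boundaries, contained in the interior of $S$, and let $U=\C\setminus\Omega$. Suppose that $Q$ and $\lambda$ are smooth and $\Delta Q>0$ near $\Omega$. Then
\begin{align*}
\log Z_{n,U}[e^{\lambda-nQ}]&=\widetilde C_1n^2+\frac{\mu(\Omega)}2\,n\log n+\widetilde C_3\,n+C_4\sqrt n
+\Bigl(\frac12-\frac p3-\frac12\int_\Omega\Delta\lambda\,dA\Bigr)\log n\\
&\quad+\widetilde C_6+\log\Theta(nx+x')+\bigO(n^{-1/2}).
\end{align*}
Here $C_4$ is given by \eqref{C4}, and $\Theta$ is the theta function of $U\cup\{\infty\}$. The numbers $\widetilde C_k$ and the vectors $x,x'\in\R^{p-1}$ are independent of $n$ and are determined by \eqref{sphere}.
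\end{theorem}

\begin{remark}
For a centered disk or annulus and radial data, Theorem~\ref{thm:main} gives the hard-wall ratios of \cite{N} without root singularity, with a sharp remainder. The annulus does not enter our proof, so it provides a check. For radii $r_1<r_2$ and $L=\log(r_2/r_1)$ one has $\detz(U)=\frac L\pi e^{-L/3}\prod_{j\ge1}(1-e^{-2jL})^2$ \cite{W}, and our formula becomes \cite[Theorem 1.6]{N}.

One part of \cite{N} is not generalized here: we do not treat jumps that merge with the wall (the hard and semi-hard regimes). Jumps at a positive distance from $\overline U$ are allowed, and they do not affect the expansion of the ratio. We also do not treat corners, or walls that meet $\partial S$.
\end{remark}

\subsection{Fluctuations of smooth linear statistics}

Let $\E_{n,U}$ denote expectation for the gas with weight $e^{-nQ}$ conditioned to avoid $U$. We use the notation of Section~\ref{sec:coeff}.

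\begin{corollary}\label{cor}
Let $U$ and $U_1\supset\overline U$ both satisfy Assumption~\ref{ass}, and let $\lambda\in C_c^\infty(U_1)$ be real. Then
\begin{align*}
\log\E_{n,U}\,e^{\sum_j\lambda(z_j)}&=n\int_{\C\setminus U}\lambda\,d\mu+n\int\lambda\,d\nu+\frac{\log(2\pi n)-1}2\int_U\Delta\lambda\,dA
+\frac12\int_{\C\setminus U}\log\rho\;\Delta\lambda\,dA\\
&\quad+\frac1{4\pi}\int_{\partial U}\dn(\lambda-\lambda^H)\log b\,ds+\frac{\mathsf v(\lambda)}2+\log\frac{\Theta(x_n)}{\Theta(x_n|_{\lambda=0})}+\bigO(n^{-1/2}),
\end{align*}
where $\mathsf v(\lambda):=\D(\lambda^H)+\frac14\int_{\C\setminus U}|\nabla\lambda|^2dA$. In particular, for simply connected $U$ the centered statistic converges in law to a Gaussian with variance $\mathsf v(\lambda)$.
\end{corollary}

\begin{proof}
Put $w=e^{-nQ}$ and $w'=e^\lambda w$. Since $Z_{n,U_1}[w']=Z_{n,U_1}[w]$, the expectation equals
\[
\frac{\mathcal P_n[w',U]\,\mathcal P_n[w,U_1]}{\mathcal P_n[w,U]\,\mathcal P_n[w',U_1]}.
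\]
Apply Theorem~\ref{thm:main} to each factor. For the last assertion, replace $\lambda$ by its real multiples.
\end{proof}

\subsection*{Organization of the paper}

Section~\ref{sec:coeff} lists the coefficients. Section~\ref{sec:strategy} reduces the problem to three propositions. Two of them are proved in Section~\ref{sec:bergman} and the third in Section~\ref{sec:layer}. Section~\ref{sec:final} completes the proofs of the theorems.

\section{List of coefficients}\label{sec:coeff}

Let $\dn$ be the outward normal derivative on $\partial U$, $ds$ arclength, and $\kappa$ the signed curvature, so that $\int_{\partial U}\kappa\,ds=2\pi\chi$. We write $f^H$ for the harmonic function in $U$ that agrees with $f$ on $\partial U$.

\begin{description}
\item[(Dirichlet and Liouville functionals)] Put
\[
\D(f,g):=\frac14\int_U\nabla f\cdot\nabla g\,dA,\qquad \D(f):=\D(f,f),\qquad
\mathcal L(f):=\D(f)+\int_{\partial U}\kappa f\,\frac{ds}{2\pi}.
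\]
Green's formula reads $\D(f,g)=\frac1{4\pi}\int_{\partial U}f\dn g\,ds-\int_Uf\Delta g\,dA$. Let $\detz(U)$ be the zeta-regularized determinant of $-\partial_x^2-\partial_y^2$ in $U$ with Dirichlet conditions.

\item[(Balayage)] Put $u:=Q-Q^H$, $b:=\frac12\dn u$ and $d\nu:=b\,ds/2\pi$. Then $b>0$ by Hopf's lemma, and $\nu$ is the balayage of $\mu|_U=\rho\,dA$ onto $\partial U$.

\item[(Theta function)] For $1\le j\le m$, let $\omega_j$ be the harmonic measure of $\Gamma_j$. Let $\mathsf M$ be the positive definite matrix $(\D(\omega_i,\omega_j))_{i,j=1}^m$. Define
\begin{equation}\label{theta}
\Theta(x):=\sum_{k\in\Z^m}e^{-2\pi^2k\cdot\mathsf Mk+2\pi i\,k\cdot x},\qquad
x_n:=\Bigl(\D\bigl(\omega_j,(nQ-\lambda+\log b)^H\bigr)\Bigr)_{j=1}^m .
\end{equation}
The function $\Theta$ is even and $\Z^m$-periodic, and it is positive on $\R^m$ by Poisson summation.

\item[(Error-function constants)] With $\Phi(x):=\log(\frac12\erfc x)$, put
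\begin{align*}
\mathcal I&:=\int_{-\infty}^0\Phi(x)\,dx+\int_0^\infty\log\bigl(\sqrt\pi\,xe^{x^2}\erfc x\bigr)dx<0,\\
\mathcal B&:=-\frac16\int_\R\Bigl((x^2+1)\Phi'(x)+\mathbf 1_{x>0}\,x(2x^2+3)\Bigr)dx .
\end{align*}
\end{description}

The coefficients in Theorem~\ref{thm:main} are
\begin{align}
C_1&:=-\tfrac12\D(u),\qquad C_2:=-\tfrac12\mu(U),\label{C1}\\
C_3&:=\int_U\Bigl(\frac12\log\frac\rho{2\pi}-\lambda\Bigr)d\mu+\int_{\partial U}(1-\log b+\lambda)\,d\nu,\\
C_4&:=\sqrt2\,\mathcal I\int_{\partial U}\sqrt\rho\,\frac{ds}{2\pi},\label{C4}\\
C_5&:=\frac\chi3+\frac12\int_U\Delta\lambda\,dA,\\
C_6&:=-\frac12\log\detz(U)+\frac12\mathcal L\bigl((\log b)^H\bigr)-\frac13\mathcal L\bigl(\tfrac12\log\rho\bigr)
+\int_{\partial U}\Bigl(\frac\rho b+\bigl(\tfrac1{16}-\mathcal B\bigr)\dn\log\rho\Bigr)\frac{ds}{2\pi}\notag\\
&\quad+\Bigl(\frac{\log2}6-\frac5{24}-2\zeta'(-1)-2\mathcal B\Bigr)\chi+\frac12\bigl(\D(\lambda^H)-\D(\lambda)\bigr)\notag\\
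&\quad-\frac12\int_U\Bigl(1+\log\frac\rho{2\pi}\Bigr)\Delta\lambda\,dA+\frac1{4\pi}\int_{\partial U}\dn(\lambda-\lambda^H)\log b\,ds.\label{C6}
\end{align}

\section{Proof strategy and preliminary estimates}\label{sec:strategy}

Until Section~\ref{sec:final} we replace $Q$ near $\overline U$ by $Q-\lambda/n$. Thus $w:=w_n=e^{-\varphi}$ near $\overline U$, with $\varphi=nQ$. Here $Q$ ranges over a bounded subset of $C^\infty$ on which $\rho$ is bounded below, and all estimates are uniform over this set. A truncation parameter $N$ will tend to infinity first. The symbol $o(1)$ refers to $N\to\infty$ at fixed $n$, while terms such as $\bigO(n^{-1/2})$ are uniform in $N$. For a positive Hermitian form $B$ and a space $V$ with a given finite basis, $\det(B|V)$ denotes the Gram determinant.

\subsection{Exact factorization}

Let $K$ be the orthogonal projection of $L^2(\C,dA)$ onto $\{P\sqrt w:\deg P<n\}$. For a holomorphic one-form $\xi=f\,dz$ on $U$, put $F=f\sqrt w$ and
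\[
B_\varphi(\xi):=\|\mathbf 1_UF\|^2,\qquad \widetilde T(\xi):=\|(I-K)\mathbf 1_UF\|^2 .
\]
The process is determinantal, so $\mathcal P_n=\det(I-\mathbf 1_UK\mathbf 1_U)$. The operator $\mathbf 1_UK\mathbf 1_U$ is self-adjoint and has finite rank, and its range consists of functions $\mathbf 1_UF$ as above. Hence
\begin{equation}\label{ratio}
\mathcal P_n=\lim_{N\to\infty}\frac{\det(\widetilde T|V_N)}{\det(B_\varphi|V_N)}
\end{equation}
for any increasing sequence of finite-dimensional spaces $V_N$ whose union is dense in the Bergman space of $U$.

\subsection{The magnetic Laplacian}

For a smooth real function $\varphi$ put $D=\bar\partial+\frac12\bar\partial\varphi$, so that $D^*=-\partial+\frac12\partial\varphi$ and $[D,D^*]=\Delta\varphi$. Then
\[
\Box_\varphi:=DD^*=-\tfrac14(\nabla-iA)^2+\tfrac12\Delta\varphi,\qquad A=\tfrac12(\varphi_x\,dy-\varphi_y\,dx).
\]
Adding $\log|k|^2$ to $\varphi$, with $k$ holomorphic and zero-free, conjugates $D$ by $k/|k|$. We call this a change of gauge.

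Let $O$ be a small neighborhood of $\overline U$. Extend $\rho$ from $O$ to a smooth positive function on $\C$ that is constant near infinity, and solve $\Delta\tilde\varphi=n\rho$. By changing $\rho$ by $\bigO(1/n)$ in each bounded component of $\C\setminus\overline O$, we can arrange that $\varphi-\tilde\varphi=\log|k|^2$ in $O$. We therefore identify the two operators in $O$, and write $\Box$ for $\Box_{\tilde\varphi}$ on $L^2(\C)$. It satisfies $\Box\ge cn$.

Fix $z_*\in\C$ and use the radial gauge
\[
A=n\tilde\rho(z-z_*)\im\bigl(\overline{(z-z_*)}\,dz\bigr),\qquad \tilde\rho(z)=2\int_0^1\rho(z_*+yz)\,y\,dy.
\]
With $\epsilon=\sqrt t$ and $\tau=nt$, the Feynman--Kac--It\^o formula \cite[\S15]{S1} gives the heat kernel with respect to $dA$:
\begin{equation}\label{FKI}
\begin{gathered}
e^{-t\Box}(z_*+\epsilon x,z_*+\epsilon x')=t^{-1}e^{-|x-x'|^2}\,\E\,\mathcal W,\\
\mathcal W=\exp\Bigl(i\tau\int_0^1\tilde\rho(\epsilon\mathsf B_y)\im(\overline{\mathsf B}_y\circ d\mathsf B_y)-\frac\tau2\int_0^1\rho(z_*+\epsilon\mathsf B_y)\,dy\Bigr).
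\end{gathered}
\end{equation}
Here $\mathsf B$ is the Brownian bridge with generator $\Delta$ from $x'$ to $x$. Write $\mathsf B$ as a linear function plus a bridge from $0$ to $0$. Then $\mathcal W$ is a smooth function of $(z_*,x,x',\epsilon,\tau)$ for $0\le\epsilon\le1$ and $\tau\ge0$, with values in every $L^p$, $p<\infty$. Since $|\mathcal W|\le e^{-c\tau}$, each derivative has norm at most $C(1+|x|+|x'|)^Ce^{-c\tau}$. For $\rho=1$, Mehler's formula gives
\begin{equation}\label{mehler}
e^{-|x-x'|^2}\E\,\mathcal W=\frac\tau{e^\tau-1}\exp\Bigl(-\frac\tau2\coth\frac\tau2\;|x-x'|^2\Bigr)
\end{equation}
when $x,x'$ are collinear with $0$.

Let $G=\int_0^\infty e^{-t\Box}dt$ be the Green kernel. By \eqref{FKI}, at a fixed distance from the diagonal $G$ and its covariant derivatives are $\bigO(n^{-\infty})$ and decay rapidly in $|z-z'|$. For $F$ smooth on $\overline U$, the distribution $D(\mathbf 1_UF)$ is the measure $-F\,dz/2\pi i$ on $\partial U$. We define the \emph{layer form}
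\begin{equation}\label{T}
T(\xi):=\bigl\langle\Box^{-1}D(\mathbf 1_UF),D(\mathbf 1_UF)\bigr\rangle
=\iint_{\partial U\times\partial U}G(z,z')\,\frac{F(z')\,dz'}{2\pi}\,\frac{\overline{F(z)\,dz}}{2\pi}.
\end{equation}

\begin{lemma}[Localization]\label{lem:loc}
We have $\det(\widetilde T|V)=(1+\bigO(n^{-\infty}))\det(T|V)$, uniformly over all finite-dimensional spaces $V$ of holomorphic forms smooth on $\overline U$.
\end{lemma}

\begin{proof}
Choose $\eta\in C_c^\infty(O)$ with $0\le\eta\le1$, $\eta=1$ near $\overline U$, and $0\notin\operatorname{supp}\nabla\eta$. The only global fact we need is the existence of a subharmonic $\psi$ such that
\begin{equation}\label{H}
\begin{gathered}
\psi\le(n-1)\log|z|^2+\bigO_n(1)\ \text{at }\infty,\\
w\le Ce^{-\psi}(1+|z|^2)^{-2}\ \text{on }\C,\qquad e^{-\psi}\le Cw\ \text{on }\operatorname{supp}\nabla\eta,
\end{gathered}
\end{equation}
with $C$ independent of $n$. For a suitable constant $c_0$, the function $\check Q=\int\log|\cdot-z|^2d\mu(z)+c_0$ is at most the original potential, with equality on $S$ \cite[Chapter I]{ST}. By Assumption~\ref{ass}, $\psi=(n-2)\check Q+\max(-\alpha,0)\log|z|^2$ satisfies \eqref{H} for large $n$.

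Put $y=\Box^{-1}D(\mathbf 1_UF)$ and $v=D^*y$. Then $\|v\|^2=T(\xi)$ and $D(\eta v-\mathbf 1_UF)=v\bar\partial\eta$. By \cite[Theorem 4.4.2]{H}, the equation $\bar\partial q=g$ has a solution with
\[
\int|q|^2e^{-\psi}(1+|z|^2)^{-2}dA\le\int|g|^2e^{-\psi}dA.
\]
Take the minimal solution for $g=w^{-1/2}v\bar\partial\eta$. By \eqref{H}, $\|q\sqrt w\|\le C\|v\bar\partial\eta\|$, and the entire function $w^{-1/2}(\eta v-\mathbf 1_UF)-q$ is a polynomial of degree less than $n$. Moreover $\eta v=D^*(\eta y)+y\,\partial\eta$ and $KD^*(\eta y)=0$. Therefore
\[
(I-K)\mathbf 1_UF=\eta v-K(y\,\partial\eta)-(I-K)(q\sqrt w).
\]

Testing $D(\mathbf 1_UF)$ against $H^1$ functions supported in $O$ gives $\|F\|_{H^{-1/2}(\partial U)}\le Cn\,T(\xi)^{1/2}$. The maps sending $F|_{\partial U}$ to $y\,\partial\eta$, $v\bar\partial\eta$ and $\sqrt{1-\eta^2}\,v$ involve only the off-diagonal part of $G$. They have norm $\bigO(n^{-\infty})$ from $H^{-2}(\partial U)$ to $L^2$, and the inclusion $H^{-1/2}(\partial U)\subset H^{-2}(\partial U)$ is of trace class. Hence, in the inner product $T$, the form $\widetilde T$ is the identity plus an operator of trace norm $\bigO(n^{-\infty})$.
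\end{proof}

\subsection{Reduction to three determinants}

By Koebe's theorem there is a conformal map, smooth up to the boundary, from $U$ onto a circle domain
\[
U_\circ=\mathbb D\setminus\bigcup_{j=1}^m\{|z-a_j|\le r_j\}
\]
that sends $\Gamma_0$ to the unit circle. Put $a_0=0$ and $r_0=1$, and let $r$ be the function equal to $r_j$ on $\Gamma_j$. We transplant $\varphi,\xi,\mu,\nu$ to $U_\circ$. Unless stated otherwise, $\rho,b,\kappa,ds,\D$ now refer to $U_\circ$. We parametrize $\Gamma_0$ by $e^{i\theta}$ and $\Gamma_j$ by $a_j+r_je^{-i\theta}$. This is the positive orientation.

Choose $h=\sum_{j=1}^mc_j\omega_j$, with $c_j$ bounded in $n$, such that $\D(\omega_j,\varphi^H-h)\in\Z$ for all $j$. Then $\varphi^H-h=\log|k|^2$ with $k$ holomorphic and zero-free. After this change of gauge,
\begin{equation}\label{gauge}
\varphi=nu+h,\qquad A|_{\partial U}=\beta\,d\theta,\qquad \beta:=\tfrac12r\,\dn\varphi=nrb+\tfrac12r\,\dn h\asymp n .
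\end{equation}
Put $c_0=0$. Let $V_N$ be the space with basis
\[
\xi_{0,l}=z^{l-1}dz\quad(1\le l\le N),\qquad \xi_{j,l}=r_j^l(z-a_j)^{-l-1}dz\quad(1\le j\le m,\ 0\le l\le N).
\]
The union of the $V_N$ is dense. On $\Gamma_j$ we have $\xi_{j,l}=\pm ie^{il\theta}d\theta$. On any other circle, $\xi_{j,l}$ has only frequencies $\le0$, with coefficients exponentially small in both $l$ and the frequency.

A \emph{universal term} $\mathcal U$ is a linear combination, with absolute constants as coefficients, of
\[
\sqrt n\int_{\partial U_\circ}\sqrt\rho\,ds,\qquad\int_{\partial U_\circ}\dn\log\rho\,ds,\qquad\chi,\qquad\D(\log\rho).
\]
Its value may change from line to line. The first three quantities are the same for $U$ and $U_\circ$. The number $\delta=\delta(U_\circ)>0$ is defined in Lemma~\ref{lem:delta}. Finally, $\det\Box_\varphi$ denotes the zeta-regularized determinant on $U_\circ$ with Dirichlet conditions.

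\begin{proposition}[Bergman determinant]\label{prop:B}
Let $\varphi\in C^\infty(\overline{U_\circ})$ be any real function with $\varphi=c_j$ on $\Gamma_j$ and $c_0=0$. Then
\begin{align*}
\log\det(B_\varphi|V_N)&=-(m+1)\log N!-(N+1)\sum_jc_j+\frac1{4\pi}\int_{\partial U_\circ}\dn\varphi\,\log\frac Nr\,ds\\
&\quad+\frac12\D(\varphi)+\log\frac{\delta\,\det\Box_\varphi}{\det\Box_0}+o(1).
\end{align*}
\end{proposition}

\begin{proposition}[Magnetic determinant]\label{prop:box}
For $\varphi$ as in \eqref{gauge},
\[
\log\det\Box_\varphi=-\frac n2\int_{U_\circ}\log\frac{n\rho}{2\pi}\,d\mu+\frac16\int_{\partial U_\circ}\kappa\log(n\rho)\frac{ds}{2\pi}+\mathcal U+\bigO(n^{-1/2}).
\]
\end{proposition}

\begin{proposition}[Layer determinant]\label{prop:T}
For $\varphi$ as in \eqref{gauge},
\begin{align*}
\log\det(T|V_N)&=-(m+1)\log N!-(N+1)\sum_jc_j+n\mu(U)\log N+\bigl(m+\tfrac12\bigr)\log2\pi-\tfrac12\log\delta\\
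&\quad+\tfrac12\D\bigl(h+(\log b)^H\bigr)+\log\Theta(x_n)-\int(\beta\log\beta-\beta)\frac{d\theta}{2\pi}\\
&\quad+\int_{\partial U_\circ}\Bigl(\frac\kappa2\log\beta+\frac\rho b\Bigr)\frac{ds}{2\pi}+\mathcal U+\bigO(n^{-1/2})+o(1).
\end{align*}
Integrals in $\theta$ are summed over all circles.
\end{proposition}

\section{Determinants on a circle domain}\label{sec:bergman}

For a function $f$ on $\partial U_\circ$, let $f_{j,l}$ denote its $l$th Fourier coefficient on $\Gamma_j$.

\subsection{Logarithmic energy and the Hardy determinant}

A holomorphic function $g$ on $U_\circ$ is determined up to a constant by $X_{j,l}=\sqrt l\,g_{j,l}$, $l\ge1$. Its negative coefficients are $\sqrt l\,g_{j,-l}=(\mathsf CX)_{j,l}$, where the Grunsky-type matrix $\mathsf C$ has exponentially decaying entries.

To a real measure $\varrho$ on $\partial U_\circ$ we attach its masses $k_j=\varrho(\Gamma_j)$, the coordinates $X_{j,l}=l^{-1/2}\int_{\Gamma_j}e^{-il\theta}d\varrho$, and the energy $\mathcal E(\varrho)=-\iint\log|z-z'|\,d\varrho\,d\varrho$. If all $k_j$ vanish, the logarithmic potential of $\varrho$ is $\re g$ up to a constant, where $g$ has the same coordinates $X$. Hence
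\begin{equation}\label{energy}
\mathcal E(\varrho)=|X|^2+\re(X^{\mathsf T}\mathsf CX).
\end{equation}
The mutual energy is symmetric, so $\mathsf C^{\mathsf T}=\mathsf C$. The real-linear map $X\mapsto\overline{\mathsf CX}$ anticommutes with multiplication by $i$, and its square is $\mathsf C^*\mathsf C$. Thus the real quadratic form \eqref{energy} has determinant $\det(I-\mathsf C^*\mathsf C)$. This is positive, because $\mathcal E$ is positive definite on measures of total mass zero.

\begin{lemma}\label{lem:delta}
Put $\delta:=\det(I-\mathsf C^*\mathsf C)/\det\mathsf M$. Then
\[
\lim_{N\to\infty}(N!)^{m+1}\det(B_0|V_N)=\delta,\qquad
\detz(U_\circ)=(2\pi)^{-m}\detz(\mathbb D)^\chi\,\delta\prod_jr_j^{1/3}.
\]
\end{lemma}

\begin{proof}
By Stokes' formula, $B_0(dg)=\sum_j\sum_{l\in\Z}l|g_{j,l}|^2=|X|^2-|\mathsf CX|^2$. The forms $\xi_{j,l}$ with $l\ge1$ are exact, and each has a single nonzero coordinate, of modulus $l^{-1/2}$. The orthogonal complement of the exact forms is spanned by the forms $\partial\omega_i\,dz$. These have Gram matrix $\mathsf M$ and residue $-\mathsf M_{ij}$ around $\Gamma_j$. So the projections of the $\xi_{j,0}$ onto this complement have Gram matrix $\mathsf M^{-1}$. This proves the first formula.

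For the second we use the gluing formula \cite{BFK,L}. If a closed surface $\Sigma$ is cut along disjoint smooth closed curves $\gamma$, then
\[
\frac{\detz'(\Sigma)}{\operatorname{area}\Sigma}=\detz(\Sigma\setminus\gamma)\,\frac{\detz'\mathsf R}{\operatorname{length}\gamma}.
\]
Here $\mathsf R$ is the jump of the normal derivative of the harmonic extension, and primes indicate that the zero eigenvalue is omitted. Take $\gamma=\partial U_\circ$ in a sphere with a fixed metric that is Euclidean near $\overline{\mathbb D}$. Then $\mathsf R-2|\partial_s|$ is smoothing, and $\detz'(2|\partial_s|)=\pi r_j$ on $\Gamma_j$.

On locally constant functions, the form of $\mathsf R$ is $4\pi\D$ of the harmonic extension. By the weighted matrix-tree theorem, its reduced determinant is $\det(4\pi\mathsf M)\operatorname{length}\gamma/\prod_j(2\pi r_j)$. The Schur complement of this block is the inverse of the compression of $\mathsf R^{-1}$ to densities with all $k_j=0$. Relative to $(2|\partial_s|)^{-1}$, that compression is the form \eqref{energy}. Therefore $\detz'\mathsf R/\operatorname{length}\gamma=(2\pi)^m/(2\delta)$. The $j$th removed disk has determinant $r_j^{-1/3}\detz(\mathbb D)$. Dividing by the same identity for $m=0$ finishes the proof.
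\end{proof}

\begin{lemma}[Hardy determinant]\label{lem:hardy}
For real $f\in C^\infty(\partial U_\circ)$, put $H_f(\xi)=\int|\xi/d\theta|^2e^f\,d\theta/2\pi$. Let $F=(f+\log r)^H$ and $[f]=\sum_j\sum_{l\ge1}l|f_{j,l}|^2$. Then
\[
\log\det(H_f|V_N)=N\sum_{j=0}^mf_{j,0}+\sum_{j=1}^mf_{j,0}+\frac{[f]+\D(F)}2+\frac12\log\frac{(2\pi)^m}\delta+\log\Theta\bigl((\D(\omega_j,F))_j\bigr)+o(1).
\]
\end{lemma}

\begin{proof}
Put $N_0=N$ and $N_j=N+1$ for $j\ge1$. We apply Andr\'eief's identity. By the confluent Cauchy formula, the determinant of the functions $\xi_{j,l}/dz$ at points $z_i$ has modulus
\[
\prod_{j\ge1}r_j^{N(N+1)/2}\prod_{1\le j<j'}|a_j-a_{j'}|^{(N+1)^2}\,
\frac{\prod_{i<i'}|z_i-z_{i'}|}{\prod_i\prod_{j\ge1}|z_i-a_j|^{N+1}} .
\]
Sort the configurations by the number $N_j+k_j$ of points on $\Gamma_j$, so that $\sum_jk_j=0$. Let $\varrho$ be the counting measure minus $N_j\,d\theta/2\pi$ on each $\Gamma_j$. The powers of $r_j$ combine to $r_j^{k_j^2+k_j}$, and we obtain
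\begin{equation}\label{cue}
\det(H_f|V_N)=e^{\sum_jN_jf_{j,0}}\sum_k\E\exp\Bigl(q(k,X)+\int F\,d\varrho\Bigr).
\end{equation}
Here the points on the circles are independent $\mathrm{CUE}(N_j+k_j)$ spectra, and $q=|X|^2-\mathcal E(\varrho)$. The self-energies cancel in $q$, which is thus a quadratic form in $(k,X)$ with exponentially decaying coefficients.

The strong Szeg\H o theorem \cite[Chapter 6]{S2} says that, for smooth real $g$ of mean zero, $\E_{\mathrm{CUE}(N)}e^{\sum g(\theta_i)}$ increases to $\exp\sum_{l\ge1}l|g_l|^2$. So for fixed $k$ the $X_{j,l}$ converge to independent standard complex Gaussians, and their Laplace transform is bounded by the Gaussian one.

Since $\mathcal E$ is positive definite and $q$ is compact, $\mathcal E\ge c(|k|^2+|X|^2)$ when $\sum k_j=0$. Maximizing $q+\frac c2|k|^2$ over real $k$ gives
\[
q\le-\tfrac c2|k|^2+\langle\mathsf AX,X\rangle,
\]
with $\mathsf A\ge0$ of trace class and $\|\mathsf A\|<1$. Write $\exp(p\langle\mathsf AX,X\rangle)$ as a Gaussian average of exponentials of linear forms, first for truncated $X$. The Laplace bound then shows that, for some $p>1$, the random variables in \eqref{cue} have $L^p$ norm $\bigO(e^{-c'|k|^2})$ uniformly in $N$. We may therefore pass to the limit, and the sum in \eqref{cue} tends to
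\[
\det(I-\mathsf C^*\mathsf C)^{-1/2}\sum_k\exp\max_{\varrho(\Gamma_j)=k_j}\Bigl(\int F\,d\varrho-\mathcal E(\varrho)\Bigr).
\]

If only the total mass is constrained to vanish, the maximizer has potential $F/2$ plus a constant on $\partial U_\circ$. The maximum is then $\frac12(\D(F)+[f])$, and the masses are $x_j=\D(\omega_j,F)$. Prescribing the masses lowers the maximum by the least energy of a measure with masses $k-x$. That energy is $\frac12(k-x)\cdot\mathsf M^{-1}(k-x)$, where $k=(k_1,\dots,k_m)$. By Poisson summation,
\[
\sum_{k\in\Z^m}e^{-\frac12(k-x)\cdot\mathsf M^{-1}(k-x)}=\det(2\pi\mathsf M)^{1/2}\,\Theta(x).\qedhere
\]
\end{proof}

\subsection{Proof of Proposition~\ref{prop:B}}

Let $d$ denote the distance to $\partial U_\circ$. Choose $\varphi_0$ equal to $c_j$ near each $\Gamma_j$. We move the weight linearly from $0$ to $\varphi_0$, and then from $\varphi_0$ to $\varphi$. Call the current weight $\phi$ and its velocity $f$. On the first leg, $\phi$ and $f$ are locally constant near the boundary. On the second, $f$ and $\phi-\varphi_0$ vanish on the boundary. On both legs, $-\int f\Delta\phi\,dA=\D(f,\phi)$.

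Let $K_{\phi,N}$ and $K_\phi$ be $e^{-\phi}$ times the diagonal of the reproducing kernel of $V_N$ and of the full weighted Bergman space. The derivative of $\log\det(B_\phi|V_N)$ along the path is $-\int fK_{\phi,N}\,dA$. Let $Y_\phi(f)$ be the derivative of $\log\det\Box_\phi$. Let $\eta_\epsilon$ be a smooth function of $d/\epsilon$ that vanishes for $d<\epsilon$ and equals $1$ for $d>2\epsilon$. We claim that, uniformly along the path,
\begin{align}
\lim_{N\to\infty}\int f(K_{\phi,N}-K_{0,N})\,dA&=\lim_{\epsilon\to0}\int f\eta_\epsilon(K_\phi-K_0)\,dA,\label{b1}\\
Y_\phi(f)-Y_0(f)&=\lim_{\epsilon\to0}\int f\eta_\epsilon(K_0-K_\phi+\Delta\phi)\,dA,\label{b2}\\
-\int fK_{0,N}\,dA&=Y_0(f)-(N+1)\sum_{j\ge1}f|_{\Gamma_j}+\frac1{4\pi}\int\dn f\,\log\frac Nr\,ds+o(1).\label{b3}
\end{align}
Combining these, integrating along the path and using Lemma~\ref{lem:delta} gives the proposition.

\begin{proof}[Proof of \eqref{b1}]
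For a bounded function $g$, let $\mathsf G(g)$ be the matrix of the form $\int g|\xi/dz|^2dA$ in the basis $\sqrt{\max(l,1)}\,\xi_{j,l}$. Let $\mathsf G_N(g)$ be its truncation to $V_N$.

Suppose that $g=g_j>0$ near $\Gamma_j$ and that $g$ is bounded below. The form $\xi_{j,l}$ is exponentially small outside a thin annulus along $\Gamma_j$, and on that annulus it is orthogonal to the other basis elements. So $\mathsf G(g)$ is $\operatorname{diag}(g_j)$ plus a matrix with exponentially decaying entries, and it is positive definite. The inverses $\mathsf G_N(g)^{-1}$ have the same structure uniformly in $N$, and they converge entrywise. Put $\varsigma_0=|z|^2$ and $\varsigma_j=r_j^2/|z-a_j|^2$, so that $l|\xi_{j,l}/dz|^2=\Delta(\varsigma_j^l/l)$. It follows that on the first leg
\begin{equation}\label{tail}
K_{\phi,N}=K_\phi-\Delta\sum_j\sum_{l>N}\frac{\varsigma_j^l}l+o(1)\qquad\text{uniformly in }U_\circ.
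\end{equation}
Thus $K_{\phi,N}-K_{0,N}$ converges uniformly to the bounded function $K_\phi-K_0$. This settles the first leg.

On the second leg it remains to compare $\phi$ with $\varphi_0$. Put $g=e^{-\phi}$ and $g_0=e^{-\varphi_0}$. Then
\[
\int f(K_{\phi,N}-K_{\varphi_0,N})\,dA=\tr\bigl[(\mathsf G_N(g)^{-1}-\mathsf G_N(g_0)^{-1})\mathsf G_N(fg)\bigr]+\tr\bigl[\mathsf G_N(g_0)^{-1}\mathsf G_N(f(g-g_0))\bigr].
\]
Since $K_0\le Cd^{-2}$, every bounded $a$ satisfies
\[
\|\mathsf G(a)\|_2^2\le C\int|a|^2d^{-2}dA,\qquad\|\mathsf G(a)\|_1\le C\int|a|\,d^{-2}dA.
\]
Both $f$ and $g-g_0$ are $\bigO(d)$. So $f(1-\eta_\epsilon)$ contributes $\bigO(\sqrt\epsilon)$, uniformly in $N$. For $f\eta_\epsilon$ we use locally uniform convergence of the kernels.
\end{proof}

\begin{proof}[Proof of \eqref{b2}]
Let $k_t^\phi$ be the Dirichlet heat kernel of $\Box_\phi$, and let a dot denote the derivative in the direction $f$. Then
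\begin{equation}\label{var}
\begin{gathered}
Y_\phi(f)=\frac d{ds}\Big|_{s=0}\frac1{\Gamma(s)}\int_0^\infty t^s\tr(\dot\Box e^{-t\Box_\phi})\,dt,\\
\tr(\dot\Box e^{-t\Box_\phi})=\frac12\int\bigl(\Delta f\,k_t^\phi(z,z)-\dot A\cdot J_t\bigr)dA,
\end{gathered}
\end{equation}
where $J_t=\im(\nabla_z-iA)k_t^\phi(z,z')|_{z'=z}$.

First let $f$ have compact support. Then $\dot\Box=DfD^*-\frac12(f\Box_\phi+\Box_\phi f)$, where $D$ has its maximal domain and $D^*$ has domain $H^1_0$. Hence
\[
\tr(\dot\Box e^{-t\Box_\phi})=-\frac d{dt}\tr\bigl[f(e^{-tD^*D}-e^{-tDD^*})\bigr].
\]
The last trace tends to $\int fK_\phi\,dA$ as $t\to\infty$. As $t\to0$ it tends to $\int f\Delta\phi\,dA$, by the interior heat expansion and $DD^*-D^*D=\Delta\phi$. Thus
\begin{equation}\label{interior}
Y_\phi(f)=\int f(\Delta\phi-K_\phi)\,dA\qquad(f\in C_c^\infty(U_\circ)).
\end{equation}

It remains to show that $(Y_\phi-Y_0)(f(1-\eta_\epsilon))\to0$. For $t\le1$ and $i=0,1$ we have the Gaussian bounds $|\nabla_z^ik_t^\phi(z,z')|\le Ct^{-1-i/2}e^{-c|z-z'|^2/t}$ \cite[IV.16]{LSU}. Conjugate by a linear phase so that $A(z')=0$. Then $\Box_\phi-\Box_0=\bigO(|z-z'|)\nabla+\bigO(1)$, and Duhamel's formula gives $k_t^\phi-k_t^0=\bigO(1)$ and $J_t=\bigO(t^{-1/2})$. So for any smooth $f$,
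\[
(Y_\phi-Y_0)(f)=\frac12\int(\gamma\,\Delta f-\dot A\cdot J)\,dA,\qquad \gamma=\int_0^\infty(k_t^\phi-k_t^0)(z,z)\,dt,\quad J=\int_0^\infty J_t\,dt.
\]
Here $J$ is bounded, while $\gamma$ is continuous and vanishes on the boundary.

On the second leg, $f(1-\eta_\epsilon)$ is supported in $\{d\le2\epsilon\}$, and has gradient $\bigO(1)$ and Laplacian $\bigO(1/\epsilon)$. The claim follows. On the first leg these bounds are worse by a factor $1/\epsilon$. But there $\Box_\phi-\Box_0$ has compact support. So the difference of the two Green kernels is smooth near the boundary and vanishes when either variable lies on it. Hence $\gamma=\bigO(d^2)$ and $J=\bigO(d)$, and the claim follows again.
\end{proof}

\begin{proof}[Proof of \eqref{b3}]
Let $R(z)$ be the diagonal value of $\Box_0^{-1}(z,z')+\log|z-z'|^2$, and let $\gamma_E$ be Euler's constant. Then $\int_0^\infty(k_t^0(z,z)-t^{-1}\mathbf 1_{t<1})\,dt=R+\gamma_E$. Now \eqref{var} gives
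\[
Y_0(f)=\frac12\int(R+2\gamma_E)\Delta f\,dA=\frac12\int R\,\Delta f\,dA+\frac{\gamma_E}{4\pi}\int\dn f\,ds.
\]
In particular $K_0=-\frac12\Delta R$, by \eqref{interior}. By \eqref{tail}, $K_{0,N}=\Delta\Xi_N+o(1)$, where $\Xi_N=-\frac12R-\sum_j\sum_{l>N}\varsigma_j^l/l$.

Comparison with the Green function of the disk, or of the exterior of a disk, gives
\[
R=2\log\frac{\bigl|r_j^2-|z-a_j|^2\bigr|}{r_j}+\bigO(d^2)\qquad\text{near }\Gamma_j,
\]
with a smooth remainder. So, up to exponentially small errors, $\Xi_N=\sum_{l\le N}1/l-\log r_j$ on $\Gamma_j$, and $\dn\Xi_N=(2N+2)/r_j$ on $\Gamma_j$ for $j\ge1$. Also $f=0$ on $\Gamma_0$, and $\Xi_N\to-R/2$ in $L^1$. Green's formula now gives \eqref{b3}.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:box}}

Extend $\rho$ smoothly and positively from $U_\circ$ to $\C$. Let $\mathsf B$ be the bridge from $0$ to $0$, and let $\mathcal W$ be as in \eqref{FKI} with $z_*=z$. For $t\le1$,
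\[
\tr e^{-t\Box_\varphi}=\frac1t\int_{U_\circ}\E\bigl[\mathcal W\,\mathbf 1_{\{z+\epsilon\mathsf B\subset U_\circ\}}\bigr]dA+\bigO(\epsilon e^{-c\tau}).
\]
Indeed, loops with $\|\mathsf B\|_\infty>\epsilon^{-1/2}$ have probability $\bigO(\epsilon^\infty)$ and weight at most $e^{-c\tau}$. For the other loops and small $\epsilon$, we may pass to the radial gauge. Below, each $F_i$ denotes a universal smooth function on $[0,\infty)$ with exponential decay, evaluated at $\tau\rho$.

First drop the indicator and expand $\E\,\mathcal W$ in $\epsilon$. By \eqref{mehler} and the rotation invariance of $\mathsf B$,
\[
\E\,\mathcal W=\frac{\tau\rho}{e^{\tau\rho}-1}+\epsilon^2\bigl(F_1\,\Delta\log\rho+F_2\,|\nabla\log\rho|^2\bigr)+\bigO(\epsilon^3e^{-c\tau}),\qquad F_1(0)=F_2(0)=0.
\]

Next we subtract the loops that leave $U_\circ$. Write $d(z)=\epsilon y$, so that $dA=\pi^{-1}\epsilon(1-\epsilon\kappa y)\,dy\,ds$. Let $\mathsf B^{\mathrm n}$ and $\mathsf B^{\mathrm t}$ be the outward normal and tangential components of $\mathsf B$. A small loop leaves the domain exactly when $y\le M_\epsilon+\bigO(\epsilon^3\|\mathsf B\|_\infty^4)$, where
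\[
M_\epsilon=\max\Bigl(\mathsf B^{\mathrm n}+\frac{\epsilon\kappa}2(\mathsf B^{\mathrm t})^2\Bigr)=M_0+\frac{\epsilon\kappa}2(\mathsf B_*^{\mathrm t})^2+R_\epsilon .
\]
Here $*$ denotes the almost surely unique time at which $\mathsf B^{\mathrm n}$ is maximal. We have $R_\epsilon\ge0$, and $\E R_\epsilon=o(\epsilon)$ by dominated convergence. Taylor expansion of $\mathcal W$ in $y$ and $\epsilon$ shows that these loops contribute
\[
\int_{\partial U_\circ}\bigl(\epsilon^{-1}F_3+F_4\,\kappa+F_5\,\dn\log\rho+F_6\,\partial_s\log\rho\bigr)ds
+\bigO\Bigl(e^{-c\tau}\Bigl(\epsilon+\frac1\epsilon\int\E R_\epsilon\,ds\Bigr)\Bigr),
\]
with $F_5(0)=F_6(0)=0$.

For $\tau=0$ we have $\mathcal W=1$, and the last remainder is exactly $-(\pi\epsilon)^{-1}\int\E R_\epsilon\,ds+\bigO(\epsilon)$. The classical Dirichlet heat trace has an expansion in powers of $\epsilon$, with constant term $\frac1{12\pi}\int\kappa\,ds$ \cite{G}. Hence $\int\E R_\epsilon\,ds=\bigO(\epsilon^2)$. The case of the disk gives $F_4(0)=1/12\pi$. The total remainder is therefore $\bigO(\sqrt t\,e^{-cnt})$. This bound also holds for $t\ge1$, where every term is $\bigO(e^{-cnt})$.

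We now compute $\log\det\Box_\varphi=-\frac d{ds}\big|_{s=0}\Gamma(s)^{-1}\int_0^\infty t^{s-1}\tr e^{-t\Box_\varphi}dt$ term by term, substituting $t\mapsto t/n\rho$ under the space integrals. The remainder gives $\bigO(n^{-1/2})$. The first term gives
\[
-\frac d{ds}\Big|_{s=0}\int(n\rho)^{1-s}\zeta(s)\,dA=-\frac n2\int\log\frac{n\rho}{2\pi}\,d\mu .
\]
The term with $F_4$ gives $F_4(0)\int\kappa\log(n\rho)\,ds$ plus a universal multiple of $\chi$. The term with $F_6$ integrates to zero, and all the others give universal terms. \qed

\section{Asymptotics of the layer determinant}\label{sec:layer}

\subsection{A symbol calculus on the boundary}

We work in $L^2(d\theta/2\pi)$ on the $m+1$ circles, with Fourier modes $e_l=e^{il\theta}$. Let $\Pi_+$, $\Pi_N$, $\Pi_{\le N}$, $\Pi_{>N}$ project onto the frequencies $l\ge1$, $1\le l\le N$, $l\le N$, $l>N$.

Put $\Lambda=(\eta^2+n)^{1/2}$. Let $\Sigma^a$ be the class of symbols with $|\partial_\theta^i\partial_\eta^jp|\le C_{ij}\Lambda^{a-j}$ uniformly in $n$. On each circle define
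\[
\Op(p)g(\theta)=\frac1{2\pi}\iint_{\R^2}\exp\Bigl(i\eta(\theta-\theta')+i\int_{\theta'}^\theta\beta\Bigr)\,p\Bigl(\frac{\theta+\theta'}2,\eta\Bigr)g(\theta')\,d\theta'\,d\eta .
\]
Up to conjugation by $\exp(i\int\beta)$, this is the semiclassical Weyl calculus with parameter $n^{-1/2}$ \cite{Z}. An operator is \emph{negligible} if its kernel is $\bigO(n^{-\infty})$ in $C^\infty$. We use the following standard facts, modulo negligible operators.
\begin{itemize}
\item For $p\in\Sigma^a$ and $q\in\Sigma^{a'}$, the product $\Op(p)\Op(q)$ has symbol $pq+\frac1{2i}(p_\eta q_\theta-p_\theta q_\eta)$ modulo $\Sigma^{a+a'-2}$. The remainder involves only derivatives of $p$ and $q$.
\item If $p\in\Sigma^a$ is elliptic and $n$ is large, then $\Op(p)$ is invertible, with inverse in $\Op(\Sigma^{-a})$.
\item If $p\in\Sigma^{-2}$, then $\Op(p)$ has trace norm $\bigO(n^{-1/2})$.
\end{itemize}
Fix $\varepsilon>0$ such that $4\varepsilon n\le\beta\le n/4\varepsilon$.

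\begin{lemma}\label{lem:modes}
Let $p\in\Sigma^a$. For $l\notin[\varepsilon n,n/\varepsilon]$ we have, in every $C^k$ norm,
\begin{equation}\label{modes}
e_{-l}\Op(p)e_l=p(\theta,l-\beta(\theta))+\bigO\bigl((n+|l|)^{a-1}\bigr).
\end{equation}
For the other $l$, the left side is polynomially bounded in $n$. If $a<1$ and $N\ge n/\varepsilon$, then
\begin{equation}\label{trace}
\tr\bigl(\Pi_N\Op(p)\bigr)=\int\frac{d\theta}{2\pi}\int_{1/2-\beta}^{N+1/2-\beta}p\,d\eta+\bigO(n^{a-1}).
\end{equation}
\end{lemma}

\begin{proof}
Write $p=p_1+p_2$, with $p_1$ supported in $|\eta|\le2\varepsilon n$ and $p_2$ in $|\eta|\ge\varepsilon n$. For $l\notin[\varepsilon n,n/\varepsilon]$, the phase of $\Op(p_1)e_l$ has $\theta'$-derivative of size $n+|l|$. So this function is $\bigO((n+|l|)^{-\infty})$. Consequently $\tr(\Pi_N\Op(p_1))$ equals the full trace up to $\bigO(n^{-\infty})$, and the full trace is $\iint p_1\,d\eta\,d\theta/2\pi+\bigO(n^{-\infty})$.

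The derivatives of $p_2$ in $\eta$ gain powers of $n+|\eta|$. Stationary phase with large parameter $n+|l|$ gives, for all $l$,
\[
e_{-l}\Op(p_2)e_l=p_2(\theta,l-\beta)+\frac1{2i}\frac d{d\theta}\bigl[\partial_\eta p_2(\theta,l-\beta)\bigr]+\bigO\bigl((n+|l|)^{a-2}\bigr).
\]
This proves \eqref{modes}. The second term has mean zero, so the midpoint rule gives \eqref{trace}.
\end{proof}

For a form $\xi$, let $\hat\xi$ be the function equal to $e^{-c_j/2}\xi/d\theta$ on $\Gamma_j$.

\begin{lemma}\label{lem:symbol}
Modulo a negligible operator, $T(\xi)=\langle\Op(\sigma)\hat\xi,\hat\xi\rangle$, where $\sigma\in\Sigma^{-1}$ is positive and elliptic. For $|\eta|\ge\sqrt n$ we have $\sigma=|\eta|^{-1}(1+\bigO(n\eta^{-2}))$, with the corresponding estimates for derivatives. Moreover,
\begin{align*}
\int\frac{d\theta}{2\pi}\int_{1/2-\beta}^{N+1/2-\beta}\log\sigma\,d\eta&=(m+1)\log\frac{\sqrt{2\pi}}{N!}+n\mu(U)\log N-\int\Bigl(\beta\log\beta-\beta-\frac{\log\beta}2\Bigr)\frac{d\theta}{2\pi}\\
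&\quad+\int\frac\rho b\,\frac{ds}{2\pi}+\mathcal U+\bigO(n^{-1/2})+o(1).
\end{align*}
\end{lemma}

\begin{proof}
In this proof $\rho,b,\kappa,ds$ refer to the original domain $U$, whose boundary is parametrized by $z(\theta)$. The quantities in the statement are the same for $U$ and $U_\circ$.

In \eqref{T}, the parts of $G$ that come from $t\ge1$, or from points at a fixed distance, are negligible. In the rest, put $z_\pm=z(\theta\pm y/2)$, and divide by $\exp(i\int A)$ taken along the arc from $z_-$ to $z_+$. The result is gauge invariant and Hermitian, and by \eqref{gauge} the removed factor is the one in the definition of $\Op$. So $\sigma$ is $1/2\pi$ times the Fourier transform in $y$ of this kernel, multiplied by an even cutoff. In particular $\sigma$ is real.

Use \eqref{FKI} with $z_*=z(\theta)$ and substitute $y=\epsilon Y$. This gives
\[
\sigma(\theta,\eta)=\int_0^1\Psi(\theta,\sqrt t\,\eta,nt,\sqrt t)\,\frac{dt}{\sqrt t}.
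\]
Here $\Psi(\theta,\cdot,\tau,\epsilon)$ is a Schwartz function that is smooth in all parameters and decays exponentially in $\tau$, together with all derivatives. A Taylor expansion in $\epsilon$ yields $\sigma=\sigma_0+\sigma_1$ modulo $\Sigma^{-3}$, with $\sigma_i\in\Sigma^{-1-i}$.

Put $a=|z'(\theta)|\sqrt{n\rho}$. By \eqref{mehler}, $\sigma_0=a^{-1}g(\eta/a)$, where
\[
g(x)=\frac1{\sqrt{2\pi}}\int_0^1\frac{e^{-x^2y/2}}{\sqrt y\,(1+y)}\,dy>0,\qquad |x|g(x)=1-x^{-2}+\bigO(x^{-4})\quad(|x|\to\infty).
\]
The derivative $\partial_\epsilon\Psi|_{\epsilon=0}$ is linear in $z''(\theta)$ and $\nabla\rho$. It vanishes at $\tau=0$, because $|z_+-z_-|^2/\epsilon^2$ is even in $\epsilon$. By scaling and Euclidean invariance,
\[
\sigma_1=\frac1{a\sqrt{n\rho}}\Bigl(\kappa\,g_1+\dn\log\rho\;g_2+\partial_s\log\rho\;g_3+\partial_s\log|z'|\;g_4\Bigr)(\eta/a),
\]
with universal functions $g_i(x)=\bigO((1+|x|)^{-4})$. This proves the first assertions.

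Now $\log\sigma=\log\sigma_0+\sigma_1/\sigma_0$ modulo $\Sigma^{-2}$, and the last part integrates to $\bigO(n^{-1/2})$. For $\sigma_1/\sigma_0$ we may extend the $\eta$-integral to $\R$, at a cost $\bigO(1/n)+o(1)$. The two tangential derivatives then integrate to zero, and the rest is a universal term.

Finally, write $\log\sigma_0=-\log|\eta|+\log(|x|g(x))$ with $x=\eta/a$. The second summand integrates in $\eta$ to
\[
a\int_\R\log(|x|g(x))\,dx+\frac{a^2}\beta+\bigO(1/n)+o(1),
\]
and $a^2/\beta=|z'|\rho/b+\bigO(1/n)$. The first summand integrates to
\[
-N\log N+N+\bigl(\beta-\tfrac12\bigr)\log N-\beta\log\beta+\beta+\tfrac12\log\beta+\bigO(1/n)+o(1).
\]
We conclude by Stirling's formula and $\int\beta\,d\theta/2\pi=n\mu(U)$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:T}}

Let $f=-\log\beta$. Let $f_-$ be the function with only frequencies $\le0$ on each circle, with real mean, and with $2\re f_-=f$. For $0\le x\le1$ put
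\[
A_x=\Op(\sigma^{x/2}),\qquad R_x=A_xe^{(1-x)f_-},\qquad \Psi_N(x)=\log\det\bigl(\xi\mapsto\|R_x\hat\xi\|^2\,\big|\,V_N\bigr).
\]
Then $\Psi_N(0)=\log\det(H_{f-c}|V_N)$, where $c=c_j$ on $\Gamma_j$. By the calculus, $\Op(\sigma)=A_1(I+\Op(\Sigma^{-2}))A_1$, and so $\Psi_N(1)=\log\det(T|V_N)+\bigO(n^{-1/2})$.

Let $\widehat V_N=\{\hat\xi:\xi\in V_N\}$, and let $P$ be the orthogonal projection onto $R_x\widehat V_N$. Then $\Psi_N'(x)=2\re\tr(P\dot R_xR_x^{-1})$, with the dot denoting $d/dx$. Modulo $\Op(\Sigma^{-2})$ we have
\[
\dot A_xA_x^{-1}=\tfrac12\Op(\log\sigma),\qquad A_xf_-A_x^{-1}=f_-+\frac x{2i}\Op(f_-'\,\partial_\eta\log\sigma).
\]
Here we used that $\partial_\theta\log\sigma\in\Sigma^0$ and $\partial_\eta\log\sigma\in\Sigma^{-1}$. Hence
\begin{equation}\label{deriv}
\Psi_N'(x)=\tr(PL)+\bigO(n^{-1/2}),\qquad L=\Op(\ell),\qquad \ell=\log(\sigma\beta)-x\,(\im f_-')\,\partial_\eta\log\sigma\in\Sigma^{1/4}.
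\end{equation}

\begin{lemma}\label{lem:proj}
Uniformly in $x$, we have $\tr((P-\Pi_N)L)=\bigO(n^{-1/2})+o(1)$.
\end{lemma}

\begin{proof}
Let $\mathcal N$ denote operators whose Fourier matrix entries are $\bigO((1+|k|+|l|)^{-\infty})$, uniformly in $n$, $N$ and $x$. An element of $\widehat V_N$ is determined by its Fourier coefficients with the indices $(j,l)$ of the basis. So $\widehat V_N$ is the range of an idempotent $J_0\in\Pi_N+\mathcal N$, and $\widehat V_N\subset\operatorname{ran}\Pi_{\le N}$.

The multipliers $M^{\pm1}$, where $M=e^{(1-x)f_-}$, preserve $\operatorname{ran}\Pi_{\le N}$. Therefore $J_1=MJ_0M^{-1}\Pi_{\le N}$ is an idempotent with range $M\widehat V_N$. Moreover,
\[
J_1\in M\Pi_+M^{-1}\Pi_{\le N}+\mathcal N=\Pi_N+\mathcal N.
\]

Put $J=A_xJ_1A_x^{-1}$ and $Y=J-\Pi_N$. The idempotent $J$ has the same range as $P$, so $JP=P$ and $J^*(I-P)=0$. This gives the Kerzman--Stein identity $P-\Pi_N=YP+Y^*(I-P)$, and hence
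\[
|\tr((P-\Pi_N)L)|\le\|LY\|_1+\|LY^*\|_1 .
\]
Split $Y=Y_0+Y_1$, where
\[
Y_0=\bigl([A_x,\Pi_+]+A_x(J_1-\Pi_N)\bigr)A_x^{-1},\qquad Y_1=[\Pi_{>N},A_x]A_x^{-1}.
\]

By Lemma~\ref{lem:modes}, the operators $n^{x/2}A_x$ and $n^{-x/2}A_x^{-1}$ preserve $\mathcal N$ under multiplication on either side. Here \eqref{modes} is used for $|l|<\varepsilon n$, and the polynomial bound for larger $|l|$ is absorbed by the rapid decay. By \eqref{modes} for $l\le0$ and self-adjointness, also $n^{x/2}[A_x,\Pi_+]\in\mathcal N$. So $Y_0\in\mathcal N$.

For $|l|<\varepsilon n$, Lemma~\ref{lem:symbol} gives $\ell(\theta,l-\beta)=\bigO((1+|l|)/n)$ in $C^\infty$. By \eqref{modes}, $L\mathcal N\subset n^{-3/4}\mathcal N$. Thus $\|LY_0\|_1+\|LY_0^*\|_1=\bigO(n^{-3/4})$.

For $Y_1$ we fix $n$. As $l\to+\infty$, we have $e_{-l}A_xe_l=l^{-x/2}(1+\bigO(1/l))$ in $C^\infty$. So the entries of $[\Pi_{>N},A_x]$ are
\[
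\bigO\bigl(N^{-1-x/2}(1+|k-N|+|l-N|)^{-\infty}\bigr).
\]
The operators $A_x^{-1}$ and $L$ have orders $x/2$ and $1/4$. Hence $\|LY_1\|_1+\|LY_1^*\|_1=\bigO_n(N^{-3/4})$.
\end{proof}

We may thus replace $P$ by $\Pi_N$ in \eqref{deriv} and apply \eqref{trace}. The term $\log\beta$ in $\ell$ contributes $-N\sum_jf_{j,0}$. The last term in $\ell$ is a derivative in $\eta$. Now $\log\sigma=f+\bigO(1/n)$ at the lower endpoint, and $\log\sigma=-\log N+o(1)$ at the upper one. So this term contributes
\[
x\int f\,\im f_-'\,\frac{d\theta}{2\pi}+\bigO(1/n)+o(1)=-x[f]+\bigO(1/n)+o(1).
\]
Integrating over $x$, we obtain
\begin{align*}
\log\det(T|V_N)&=\log\det(H_{f-c}|V_N)-N\sum_jf_{j,0}-\frac{[f]}2\\
&\quad+\int\frac{d\theta}{2\pi}\int_{1/2-\beta}^{N+1/2-\beta}\log\sigma\,d\eta+\bigO(n^{-1/2})+o(1).
\end{align*}
Insert Lemmas~\ref{lem:hardy} and~\ref{lem:symbol}. The function $F$ of Lemma~\ref{lem:hardy} is $-h-(\log nb)^H+\bigO(1/n)$ in $C^1$. By the choice of $h$, the argument of $\Theta$ is $-x_n+\bigO(1/n)$ modulo $\Z^m$. Finally,
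\[
\sum_{j\ge1}f_{j,0}+\frac12\int\log\beta\,\frac{d\theta}{2\pi}=\frac12\int\kappa\log\beta\,\frac{ds}{2\pi},
\]
because $\kappa\,ds=d\theta$ on $\Gamma_0$ and $\kappa\,ds=-d\theta$ on the other circles. \qed

\section{Proofs of the main theorems}\label{sec:final}

\subsection{Proof of Theorem~\ref{thm:main}}

\paragraph{Assembling the determinants.}
By \eqref{ratio} and Lemma~\ref{lem:loc}, we must subtract the expansion in Proposition~\ref{prop:B} from that in Proposition~\ref{prop:T}. From \eqref{gauge},
\begin{align*}
\D(\varphi)&=n^2\D(u)+\D(h),\\
\frac1{4\pi}\int\dn\varphi\,\log\frac Nr\,ds&=n\mu(U)\log N-n\int\log r\,d\nu-\D\bigl(h,(\log r)^H\bigr),\\
\int(\beta\log\beta-\beta)\frac{d\theta}{2\pi}&=n\int(\log(nrb)-1)\,d\nu+\D\bigl(h,(\log rb)^H\bigr)+\bigO(1/n),\\
\int\frac\kappa2\log\beta\,\frac{ds}{2\pi}&=\int\frac\kappa2\log(nb)\frac{ds}{2\pi}-\frac12\sum_j\log r_j+\bigO(1/n).
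\end{align*}
All terms containing $N$, $c_j$ or $h$ cancel. Since $\det\Box_0=4^{-\chi/6}\detz(U_\circ)$, Lemma~\ref{lem:delta} gives
\[
\log\det\Box_0-\frac32\log\delta-\frac12\sum_j\log r_j+\Bigl(m+\frac12\Bigr)\log2\pi=-\frac12\log\detz(U_\circ)+\mathcal U .
\]
Inserting Proposition~\ref{prop:box}, we arrive at
\begin{align}
\log\mathcal P_n&=-\frac{n^2}2\D(u)+\frac n2\int\log\frac{n\rho}{2\pi}\,d\mu+n\int(1-\log nb)\,d\nu+\frac\chi3\log n+\log\Theta(x_n)\notag\\
&\quad-\frac12\log\detz(U_\circ)+\frac12\mathcal L\bigl((\log b)^H\bigr)-\frac13\mathcal L\bigl(\tfrac12\log\rho\bigr)+\int\frac\rho b\,\frac{ds}{2\pi}+\mathcal U+\bigO(n^{-1/2}).\label{pre}
\end{align}

\paragraph{The four absolute constants.}
Let $Q$ be radial, smooth and strictly subharmonic, let $\lambda=0$, and let $U=\{|z|<R\}$ with $\overline U$ inside the droplet. By \cite[Theorem 1.8]{N}, the expansion of $\log\mathcal P_n$ then has the term $\mathcal IR\sqrt{2n\rho(R)}$, and its constant term is
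\[
\frac{\log R}6+\frac{\log b}2-\frac{\log\rho(R)}6-\frac{\D(\log\rho)}{12}+\frac{R\rho(R)}b+\Bigl(\frac1{16}-\mathcal B\Bigr)\frac{R\rho'(R)}{\rho(R)}+\frac{\log2\pi}4-\zeta'(-1)-2\mathcal B .
\]
To translate from the notation of \cite{N}, use $b=\tau_R/R$ and $\mathcal B=\beta_{\rm in}+\beta_{\rm out}$, together with
\[
\alpha_{\rm in}+\alpha_{\rm out}+2\mathcal B=\lim_{x\to\infty}\bigl(-\Phi(x)-x^2-\log x\bigr)=\log(2\sqrt\pi).
\]
By \cite{W}, the disk has $\log\detz(U)=-\frac13\log R-\frac16\log2-\frac12\log\pi-2\zeta'(-1)-\frac5{12}$. The quantities $\D(\log\rho)$, $R\rho'(R)/\rho(R)$ and $1$ are linearly independent as $Q$ varies. Comparison with \eqref{pre} therefore shows that
\[
\mathcal U=C_4\sqrt n+\Bigl(\frac1{16}-\mathcal B\Bigr)\int\dn\log\rho\,\frac{ds}{2\pi}+\Bigl(\frac{\log2}6-\frac5{24}-2\zeta'(-1)-2\mathcal B\Bigr)\chi .
\]

\paragraph{Return to the original domain.}
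Let $g$ be the logarithm of the modulus of the derivative of the map $U_\circ\to U$. Passing from $U$ to $U_\circ$ adds $g$ to both $\log b$ and $\frac12\log\rho$. The function $g$ is harmonic. It has zero flux through each $\Gamma_j$, since the map preserves the rotation number of each boundary curve. So $x_n$ is unchanged. The term of order $n$ is unchanged because $\int g\,d\mu=\int g\,d\nu$ on the closure of the domain.

The transformation rule for $\kappa$ gives $\mathcal L_{U_\circ}(f+g)=\mathcal L_U(f)+\mathcal L_{U_\circ}(g)$. The Polyakov--Alvarez formula \cite{OPS} reads
\[
\log\detz(U_\circ)=\log\detz(U)+\tfrac13\mathcal L_{U_\circ}(g).
\]
As $-\frac16+\frac12-\frac13=0$, formula \eqref{pre} holds with every quantity computed in $U$.

\paragraph{The perturbation.}
Recall that $Q$ stood for $Q-\lambda/n$. With $\lambda_0=\lambda-\lambda^H$, we must replace $u$, $\rho$, $b$ in \eqref{pre} by
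\[
u-\frac{\lambda_0}n,\qquad\rho-\frac{\Delta\lambda}n,\qquad b-\frac{\dn\lambda_0}{2n}.
\]
We have $\D(u,\lambda_0)=\int\lambda\,d\nu-\int_U\lambda\,d\mu$ and $\D(\lambda_0)=\D(\lambda)-\D(\lambda^H)$. A first-order Taylor expansion of the remaining terms gives \eqref{C1}--\eqref{C6}, with an additional error $\bigO(n^{-1/2})$. \qed

\subsection{Proof of Theorem~\ref{thm:ext}}

The values of the weight outside $\Omega$ do not affect $Z_{n,U}$, so we may choose them freely. Write $\mu$ as a smooth measure that equals $\mu$ near $\Omega$, plus a positive measure supported away from $\Omega$. Mollify the latter with a small radial kernel. The corresponding potential $V_1$, normalized like $\check Q$, is smooth and subharmonic and equals $Q$ near $\Omega$.

Fix $z_0$ in the interior of $\Omega$. Let $\eta$ be a cutoff that equals $1$ near $\Omega$ and is supported in $\{\Delta V_1>0\}$. For small $\epsilon>0$, put
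\[
V=V_1+\epsilon(1-\eta)|z-z_0|^{-2}.
\]
Then $V=Q$ near $\Omega$, the difference $V-\log(1+|z|^2)$ is smooth on the Riemann sphere, and $\Delta V\,dA$ is a positive area form on the sphere. Extend $\lambda$ from a neighborhood of $\Omega$ so that $\lambda+\log(1+|z|^2)$ is smooth on the sphere.

The substitution $z=z_0+1/z'$ turns the weight $e^{\lambda-nV}$ into a weight $w'=e^{\lambda'-nV'}$ of the same type, with $V'=V+\log|z'|^2$ and $\lambda'=\lambda-\log|z'|^2$. It turns $U\cup\{\infty\}$ into a bounded domain $U'$ with $p$ boundary curves. Thus
\begin{equation}\label{sphere}
\log Z_{n,U}[e^{\lambda-nQ}]=\log Z_{n,\emptyset}[w']+\log\mathcal P_n[w',U'].
\end{equation}
The global assumptions in Theorem~\ref{thm:main} were used only through \eqref{H}, which holds here with $\psi=(n-1)V'$. So that theorem applies to the last term of \eqref{sphere}. Its coefficients involve
\[
\chi=2-p,\qquad\int_{U'}\Delta V'\,dA=1-\mu(\Omega),\qquad\int_{U'}\Delta\lambda'\,dA=-1-\int_\Omega\Delta\lambda\,dA .
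\]

For the weight $(1+|z|^2)^{-n-1}$, the unconstrained partition function is $n!\prod_{j<n}\frac{j!\,(n-1-j)!}{n!}$. Its logarithm is $\frac12n\log n+\frac13\log n$, plus a quadratic polynomial in $n$, plus $\bigO(1/n)$. Interpolate the logarithm of the weight linearly between this one and $w'$. The derivative of $\log Z_{n,\emptyset}$ along the path is the integral of a smooth function, affine in $n$, against the Bergman density of a positive line bundle on the sphere. That density has an expansion $nb_0+b_1+b_2/n+\bigO(n^{-2})$, uniformly along the path \cite[Theorem 4.1.1]{MM}. So the interpolation changes only the quadratic polynomial, up to $\bigO(1/n)$. Adding the two terms in \eqref{sphere} proves the theorem. \qed

\end{document}
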